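\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\diam}{\operatorname{diam}}

\title{A real quadratic H\'enon map with a wandering Fatou component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the real quadratic H\'enon family contains maps with a wandering Fatou component. The component meets $\R^2$, where it gives a contracting wandering domain. Such parameters are dense in open subsets of the parameter plane, and these open sets accumulate on every dissipative parameter with a generically unfolding quadratic homoclinic tangency. The proof combines a chain of homoclinic folds with an infinite sequence of parabolic implosions.
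\end{abstract}

\section{Introduction}

By Sullivan's theorem \cite{Su}, every Fatou component of a rational function is eventually periodic. In several variables this fails. The first polynomial counterexamples were skew products, obtained in \cite{ABDPR} by parabolic implosion. Hahn and Peters \cite{HP} carried the method over to polynomial automorphisms of $\C^4$, and singled out the case of $\C^2$ as the main remaining problem. Berger and Biebler \cite{BB} solved it with H\'enon maps of degree $6$, and noted that degree $5$ is also possible. Their mechanism is different, and goes back to Colli and Vargas \cite{CV} and to Kiriki and Soma \cite{KS}. It uses five parameters to unfold five homoclinic tangencies. They asked whether examples exist in degree at most $4$.

The most studied case is the original H\'enon family
\begin{equation}\label{eq:henon}
f_{a,b}(z,w)=(z^2+a-bw,\,z),
\end{equation}
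which has only two parameters. For real $a,b$ the existence of wandering domains is also a problem of real dynamics, raised by van Strien \cite{vS} and by Lyubich and Martens \cite{LM}, and repeated in \cite{KS}.

We call a Fatou component $\mathcal U$ \emph{contracting} if its points have bounded forward orbits and $\diam f^n(L)\to0$ for every compact $L\subset\mathcal U$. If such a component is wandering and meets $\R^2$, then it contains a real disk whose iterates are pairwise disjoint, have diameters tending to zero, and do not converge to a periodic orbit in the examples below.

\begin{theorem}\label{thm:main}
There are real numbers $a$ and $b\ne0$ for which the quadratic H\'enon map \eqref{eq:henon} has a contracting wandering Fatou component that meets $\R^2$.
\end{theorem}

Degree two is the lowest possible. Theorem \ref{thm:main} is a consequence of the following more precise statement.

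\begin{theorem}\label{thm:dense}
Let $P$ be a real polynomial of degree at least two and $f_{a,b}(z,w)=(P(z)+a-bw,z)$. Suppose that $0<|b_0|<1$, and that a saddle of $f_{a_0,b_0}:\R^2\to\R^2$ has a quadratic homoclinic tangency which unfolds generically with $a$. Then every neighborhood of $(a_0,b_0)$ in $\R^2$ contains a non-empty open set in which a dense set of maps have a contracting wandering Fatou component that meets $\R^2$.
\end{theorem}

Such tangencies exist for $P(z)=z^2$ and all small $b\neq0$; see \cite{KLS} or Step 1 in Section \ref{sec:B}. They persist when a small multiple of $z^d$ is added to $P$. Taking products with linear contractions, we obtain polynomial automorphisms of $\C^n$ of degree $d$ with a wandering Fatou component for all $n\ge2$ and $d\ge2$.

As in \cite{CV,KS,BB}, the wandering domain passes through an infinite chain of folds, and each fold imposes a condition on the parameters. The difficulty is to meet all conditions with two parameters. We do this by closing the last few folds into a cycle which is almost semi-parabolic. The orbit that passes through the resulting eggbeater is very sensitive to the parameter but is not expanded. As observed in \cite{HP}, the fixed point with two neutral directions used in \cite{ABDPR} is not available for dissipative maps of $\C^2$. It is replaced here by a new cycle at every step, with one almost neutral direction. That parabolic techniques might help in low degree was suggested in \cite{BB}.

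We mention some other results on the real family. Kiriki and Soma \cite{KS} found contracting wandering domains for $C^r$ perturbations of \eqref{eq:henon}, $r<\infty$, which lie outside the family. Ou \cite{Ou} proved that there are no wandering domains for strongly dissipative infinitely renormalizable H\'enon maps. Boro\'nski and \v Stimac \cite{BoS} have announced wandering domains for H\'enon maps with strange attractors. We know of no earlier example in the family \eqref{eq:henon} that is contracting or lies in the Fatou set. See \cite{B26} for a recent survey.

\medskip
Our proof uses both parameters. We do not know whether the Jacobian $b$ can be prescribed.

\section{Preliminaries and outline of the paper}\label{sec:prelim}

A holomorphic map is called \emph{real} if it commutes with complex conjugation. Let $F=F_t$ be a fixed iterate of $f_t$, where $t=(a,b)$ ranges over a complex neighborhood of a real parameter. A \emph{horseshoe} is a mixing, locally maximal, hyperbolic Cantor set of $F|\R^2$. It is also hyperbolic for the complex map, and its points and their local invariant manifolds move holomorphically with $t$. We use shadowing, bounded distortion and the inclination lemma without further comment; see \cite{PT}.

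Let $p$ be a real saddle fixed point of $F$ with unstable multiplier $\lambda$ and stable multiplier $\lambda_s$. We assume that $p$ has a real transverse homoclinic point and that
\begin{equation}\label{eq:diss}
|\Jac F|<|\lambda|^{-10^9}.
\end{equation}
(No constant in this paper is optimized.) Fix a horseshoe $\Lambda_0\ni p$ whose orbits spend so much time near $p$ that $\|DF^m\|\le C|\lambda|^{2m}$ on $\Lambda_0$ for $m\geq0$.

Choose real holomorphic coordinates $(u,v)\in\D^2$ on a small neighborhood of $p$, depending holomorphically on $t$, such that
$$
W^u_{\rm loc}(p)=\{v=0\},\qquad W^s_{\rm loc}(p)=\{u=0\},\qquad F(u,0)=(\lambda u,0).
$$
We call this neighborhood \emph{the chart}. Let $\Sigma$ be a small open and closed neighborhood of $p$ in $\Lambda_0\cap\{u=0\}$. The local unstable manifolds of the points $\omega\in\Sigma$ are disjoint holomorphic graphs $v=\gamma_\omega(u,t)$ with $|\gamma_\omega|<1/2$, which we call \emph{leaves}. By bounded distortion there is a constant $C_0$ such that, for all real $t$ in a small neighborhood:
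\begin{enumerate}[(L1)]
\item for $\omega\neq\omega'$ and $u\in[-\frac12,\frac12]$, the ratio $|\gamma_\omega(u)-\gamma_{\omega'}(u)|/|\gamma_\omega(0)-\gamma_{\omega'}(0)|$ lies in $[1/C_0,C_0]$;
\item for every $\omega\in\Sigma$ and $0<s\le1/C_0$ there is $\omega'\in\Sigma$ with $s/C_0\le|\gamma_\omega(0)-\gamma_{\omega'}(0)|\le s$.
\end{enumerate}

The \emph{gaps} of a Cantor set $K\subset\R$ are the components of $\R\setminus K$. The set $K$ has \emph{thickness} at least $\tau$ if $\operatorname{dist}(J,J')\ge\tau\min(|J|,|J'|)$ for any two distinct gaps that are not both unbounded.

A quadratic homoclinic tangency of $p$ corresponds to a non-degenerate critical point, with critical value zero, of the first coordinate of $u\mapsto F^n(u,0)$ for some $n$. The critical value is a holomorphic function of $t$, called the \emph{splitting function}.

\begin{definition}
A real parameter $t_*$ in the above neighborhood is \emph{$\tau$-admissible} if:
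\begin{enumerate}[(H1)]
\item $\Lambda_0$ is contained in a horseshoe $\Lambda$, and $\Lambda\cap\{v=0\}$ contains a Cantor set whose continuation $\mathcal K_t$ has thickness at least $\tau$ in the coordinate $u$ for all real $t$ near $t_*$;
\item $p$ has two real quadratic homoclinic tangencies whose splitting functions have linearly independent differentials at $t_*$.
\end{enumerate}
\end{definition}

Theorem \ref{thm:dense} follows at once from the next two propositions, since $f_t$ and $F_t$ have the same Fatou components.

\begin{propA}
There is $\tau$, depending only on $C_0$, such that every $\tau$-admissible parameter is a limit of real parameters for which $F_t$ has a contracting wandering Fatou component that meets $\R^2$.
\end{propA}

\begin{propB}
In the setting of Theorem \ref{thm:dense}, every neighborhood of $(a_0,b_0)$ contains a non-empty open set $\mathcal N\subset\R^2$ over which there are $F$, $p$, $\Lambda_0$ and $C_0$ as above, such that for every $\tau$ the $\tau$-admissible parameters are dense in $\mathcal N$.
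\end{propB}

\begin{remark}
Here is the count behind Proposition A. A fold followed by an expansion $A$ sends a disk of radius $\rho_k$ to a disk of radius $\rho_{k+1}=A\rho_k^2$. At step $k$ we confine both parameters to a window of relative size $1/S$, where $S$ is about $\rho_k^{-1/2}$. To continue, we need two orbits that move independently, and by a definite amount, across this window. One is obtained by a hyperbolic expansion by the factor $S$. The other is obtained from the eggbeater, at no expansion. The expansions of earlier steps need not be repeated, because both orbits run through the existing chain of folds, which inherits their sensitivity to the parameter. Hence $A$ is about $S$, and $\rho_{k+1}$ is about $\rho_k^{3/2}$. We use the exponent $6/5$ to leave room for smaller losses.
\end{remark}

In Section \ref{sec:B} we deduce Proposition B from classical results on homoclinic bifurcations. In Section \ref{sec:folds} we introduce approximate folds, and in Section \ref{sec:A} we use them to prove Proposition A.

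\section{Thick horseshoes, two tangencies and the proof of Proposition B}\label{sec:B}

\subsection{Two known results}

The first is the renormalization theorem; see \cite[\S3.4]{PT}, and \cite{B18} for two-parameter families without linearization assumptions.

\begin{theorem}\label{thm:ren}
In the setting of Theorem \ref{thm:dense}, let $J$ be a small interval around $b_0$. There are integers $n\to\infty$, reparametrizations $a=a_n(c,b)$, and local coordinates $(X,Y)$ depending on $(c,b)$, in which $f_{a,b}^n$ converges to $(X^2+c,X)$. The convergence is $C^3$ on compact sets of $(X,Y,c)$ and uniform in $b\in J$. The parameters $(a_n(c,b),b)$ converge to the curve on which the tangency persists.
\end{theorem}

The second is Newhouse's theorem \cite{Ne} in the parametric form due to Robinson \cite{Ro}. See \cite[Chapter 6 and Appendix 4]{PT}, and also \cite{KLS,BdS}.

\begin{theorem}\label{thm:newhouse}
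Consider a smooth family of surface diffeomorphisms with one parameter $s$ and a dissipative saddle fixed point $p$ for which $\log|\lambda_s|/\log|\lambda|$ is irrational. Suppose that a quadratic homoclinic tangency of $p$ unfolds generically at $s=0$. Then for every $\tau$ there are intervals $I$, arbitrarily close to $0$, with the following properties. For $s\in I$, the point $p$ lies in a horseshoe whose intersection with $W^u_{\rm loc}(p)$ contains a Cantor set, moving by hyperbolic continuation, of thickness larger than $\tau$. For a dense set of $s\in I$, the point $p$ has a generically unfolding quadratic homoclinic tangency. Both properties persist for nearby families.
\end{theorem}

\subsection{Proof of Proposition B}

\subsubsection*{Step 1}
Let $\alpha(c)$ be the negative fixed point of $X^2+c$. At the real root $c\approx-1.5437$ of $c^3+2c^2+2c+2$, the critical orbit is $0\mapsto c\mapsto-\alpha\mapsto\alpha$. The point $0$ also has a backward orbit that avoids $0$ and converges to $\alpha$. For the map $(X^2+c,X)$, the unstable manifold of $(\alpha,\alpha)$ therefore contains an arc of the parabola $X=Y^2+c$ around $(c,0)$. It is quadratically tangent there to the line $X=c$, which lies in the stable manifold. The tangency unfolds generically, because
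$$
\frac{d}{dc}\bigl(c^2+c+\alpha(c)\bigr)=2c+1+(1-4c)^{-1/2}\ne0 .
$$
This situation persists under small $C^3$ perturbations of the family.

By Theorem \ref{thm:ren}, for large $n$ the map $F=f^n_{a,b}$ has a saddle fixed point $p$ with a generically unfolding quadratic homoclinic tangency along an analytic curve $a=a(b)$, $b\in J$. Along this curve $\lambda$ is uniformly close to $2\alpha\approx-1.68$, while $\Jac F=b^n$. So for large $n$ we have $\lambda<0$, the inequality \eqref{eq:diss} holds, and
$$
\theta=\log|\Jac F|/\log|\lambda|
$$
is not constant along the curve.

\subsubsection*{Step 2}
Call a parameter \emph{good} if $p$ has a quadratic homoclinic tangency with splitting function $\Delta$ such that $d\Delta\wedge d\theta\ne0$. Good parameters exist by Step 1. Moving slightly along $\{\Delta=0\}$, we may make $\theta$ irrational. Theorem \ref{thm:newhouse} then applies along the level curve of $\theta$, and its conclusion extends to nearby level curves. Hence good parameters are dense in an open set $\mathcal N$ on which $p$ has a transverse homoclinic point. We shrink $\mathcal N$ so that $\Lambda_0$, the chart and $C_0$ can be chosen over all of it.

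Given $\tau$, apply the same argument at any good parameter in $\mathcal N$. It gives a good parameter $t_1$, arbitrarily close, at which $p$ lies in a horseshoe containing a Cantor set as in (H1). Two horseshoes through $p$ are contained in a common one, so (H1) holds near $t_1$.

\subsubsection*{Step 3}
We create a second tangency by varying the modulus $\theta$, as in \cite{GST}. Since $p$ has a transverse homoclinic point, $W^u(p)$ contains graphs $v=\lambda_s^n\gamma_n(u,t)$ and $W^s(p)$ contains graphs $u=\lambda^{-m}\gamma'_m(v,t)$ for all large $n,m$. The functions $\gamma_n,\gamma_m'$ are real holomorphic and uniformly bounded away from $0$ and $\infty$, and their signs do not depend on $n,m$. Replacing the two axes by these graphs changes the splitting function $\Delta$ into
$$
\Delta_{n,m}=\Delta+\lambda_s^n\,e_{n,m}(t)-\lambda^{-m}e'_{n,m}(t).
$$
Here $e_{n,m}$ and $e'_{n,m}$ have the same properties, as one sees by differentiating the critical value along the linear interpolation between the axes and the graphs.

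On the real curve $\{\Delta=0\}$ the equation $\Delta_{n,m}=0$ reads $\lambda_s^n\lambda^m=e'_{n,m}/e_{n,m}$. Since $\lambda<0$, the signs agree if $m$ has the right parity. The equation then becomes
$$
n(\theta(t)-1)+m=O(1),
$$
where the right side has bounded derivative. Take $n$ large and $m$ within distance $2$ of $n(1-\theta(t_1))$. Since $d\theta\neq0$ along the curve, there is a simple solution at distance $O(1/n)$ from $t_1$. It satisfies (H1) and (H2). \hfill$\square$

\section{Approximate folds}\label{sec:folds}

From now on $t_*$ is a $\tau$-admissible parameter, where $\tau$ is large in terms of $C_0$.

\subsection{Scales}

Define
$$
r_0=100,\quad r_1=199,\quad r_2=396,\quad r_3=560,\qquad r_k=720\,(6/5)^{k-4}\quad(k\ge4),
$$
and, with $j=j(k)=\max(0,k-20)$,
$$
\ell_k=2r_{k-1}-r_k,\qquad h_k=r_j-2^{j-k}r_k=\sum_{i=j+1}^k2^{j-i}\ell_i .
$$

\begin{lemma}\label{lem:num}
Let $k\ge2$. Then $r_k/20000\le\ell_i\le 2r_i/3$ for $j(k)<i\le k$, so that $h_k\ge r_k/40000$. Moreover
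\begin{equation}\label{eq:budget}
\ell_{k+1}-h_{k+1}\ \ge\ \frac{r_k}2+2h_k+\frac{r_k}{200}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\ell_1,\dots,\ell_4=1,2,232,400$ and $\ell_i=2r_i/3$ for $i\ge5$. Also $r_{21}<16000$, and $r_{i+19}<35r_i$ for $i\ge3$. This gives the first claim.

Inequality \eqref{eq:budget} says that $\frac32r_k-r_{k+1}-2h_k-h_{k+1}\ge r_k/200$. Since $h_2,\dots,h_6$ are $1,30,55,73,83.8$, the left side equals $2,5,33,29.4$ for $k=2,3,4,5$, which suffices. For $k\ge6$ we have $\frac32r_k-r_{k+1}=0.3\,r_k$ and $h_k,h_{k+1}\le r_{j(k+1)}\le0.097\,r_k$.
\end{proof}

The construction depends on one small number $\rho>0$. Put
$$
\rho_k=\rho^{r_k},\qquad \kappa=10^{-6},\qquad \e_k=\rho_k^{\kappa},\qquad \eta=1/\log(1/\rho).
$$
The symbols $o(\cdot)$, $O(\cdot)$ and $\asymp$ refer to $\rho\to0$ and are \emph{uniform in $k$}, as are the constants $C$. For example, $\e_k^{1/2}\log(1/\e_k)=o(\eta)$. Our functions are holomorphic, so estimates on a polydisk of fixed size extend to the derivatives on a smaller polydisk.

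\subsection{Gates and folds}

A \emph{patch} is an open set $\Omega$ of complex parameters near $t_*$, invariant under conjugation, with a real biholomorphism onto a bidisk. A \emph{gate} over $\Omega$ is a coordinate system
$$
x=u-q(t),\qquad y=\nu\,(v-\gamma_\omega(u,t))
$$
on the chart, where $\omega\in\Sigma$, $\nu\in\R\setminus\{0\}$, and $q$ is real holomorphic with $|q|<1/3$. Its \emph{center} is the point $x=y=0$. The coordinates $(u,v)$ themselves form the \emph{saddle gate}. We will construct gates $\g_0,\g_1,\dots$ with data $q_i,\nu_i,\omega_i$.

\begin{definition}
An iterate $H$ of $F$ is a \emph{fold} from $\g_i$ to a gate $\g$ over $\Omega$, with \emph{coefficient} $A\in\R\setminus\{0\}$, real holomorphic \emph{offset} $\mu(t)$, \emph{range} $w$, \emph{error} $e$ and \emph{height} $h$, if the following holds for $t\in\Omega$. Whenever $|A|(|x|^2+|y|)<w$ in the gate $\g_i$, the point $H(x,y)$ lies in the chart, and its coordinates in $\g$ satisfy
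\begin{equation}\label{eq:fold}
|x'-\mu(t)-A(x^2+y)|\le e\,|A|\,(|x|^2+|y|+\rho_i^2),\qquad |y'|\le h .
\end{equation}
\end{definition}

New folds come from the following observation. Its point is that the final error does not depend on the size of the term $o(1)$, so that errors do not accumulate.

\begin{lemma}\label{lem:taylor}
Let $\Psi(X,Y,\sigma)=\varphi(X^2+Y,\sigma)+o(1)$ on a polydisk of fixed size around $0\in\C^2\times\C^2$. Suppose that $\Psi$ and $\varphi$ are real holomorphic and bounded, and that $|\partial_1\varphi(0,0)|\asymp1$. Then for $\sigma$ in a fixed neighborhood of $0$, the function $\Psi(\cdot,0,\sigma)$ has a unique critical point $X_c(\sigma)$ near $0$, and $X_c=o(1)$. There are real constants $A,\nu$ with $|A|\asymp1$ and $\nu=1+o(1)$ such that
$$
\Psi(X,Y,\sigma)-\Psi(X_c,0,\sigma)=A\bigl((X-X_c)^2+\nu Y\bigr)+O(\sqrt{\e_k})\bigl(|X-X_c|^2+|Y|\bigr)
$$
whenever $|X-X_c|^2,|Y|,|\sigma|\le\e_k$.
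\end{lemma}

\begin{proof}
The critical point is given by Rouch\'e's theorem. Let $A=\frac12\partial_X^2\Psi$ and $A\nu=\partial_Y\Psi$, evaluated at $(X_c(0),0,0)$, and apply Taylor's formula at $(X_c(\sigma),0,\sigma)$.
\end{proof}

The next lemma uses the horseshoe to steer a fold into a prescribed gate, with a prescribed expansion.

\begin{lemma}\label{lem:steer}
Let $k\ge2$, $i\le k$ and $w\le\e=\e_k$. Let $H$ be a fold from $\g_i$ to the saddle gate over $\Omega$, with coefficient $A$, offset $\mu$, range $w$, error $e\le1/2$ and height $\rho_k^{10}$. Assume that:
\begin{enumerate}[(i)]
\item $\mu$ and a second function $\tilde\mu$ map $\Omega$ by a real biholomorphism onto $D(u_0,w)\times\Delta$, where $\Delta$ is a disk and $u_0\in[-\frac12,\frac12]$;
\item $(u_0,0)\in\Lambda$ for a real parameter $t_0$, and $|t-t_0|=o(w)$ on $\Omega$;
\item $\g$ is a gate over $\Omega$ with $|\nu|\le1/\e$, whose function $q$ oscillates by at most $\e$;
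\item $D$ is a number with $1/(\e^2w)\le D\le1/\rho_k$ and $1\le|A|D\le\e/\rho_i^2$.
\end{enumerate}
Then there are a patch $\Omega'\subset\Omega$ and a fold $H'$ from $\g_i$ to $\g$ over $\Omega'$, with range $\e$, error $e+o(\eta)$, height $\rho_k^{20}$, and coefficient satisfying $|A|D/C\le|A'|\le|A|D$. Its offset $\mu'$ and $\tilde\mu$ map $\Omega'$ biholomorphically onto $D(0,\e)\times\Delta$. On $\Omega'$ we have
\begin{equation}\label{eq:move}
|\mu-u_0|\le\frac1{\e D}+C|t-t_0| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega$ label the leaf of $\g$, and let $m$ be minimal with $|\Jac F|^{m/2}\le\rho_k^{22}$. By \eqref{eq:diss}, orbits of length $m$ in $\Lambda_0$ expand by at most $\e^{-1/2}$. Since $\Lambda$ is mixing, there is a point $(z,0)\in\Lambda$ whose orbit first shadows that of $(u_0,0)$, then makes a bounded number of steps, and then shadows $F^{-m}\omega,\dots,\omega$. Let $n$ be the total time. We choose the length of the first part so that the total expansion at $t_0$ is comparable to $D$. Then $n=O(\log1/\e)$. The first part expands by at least $D\e^{1/2}/C$, so
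$$
|z(t)-u_0|\le C/(D\e^{1/2})+C|t-t_0| .
$$

The map $F^n$ sends a disk around $z(t)$ in $\{v=0\}$ onto a graph over $\{|u|<1\}$. Let $\Phi_t:\D\to\C$ be the corresponding univalent inverse; it is holomorphic in $t$. For $|t-t_0|\le\sqrt\e$ the expansion along the orbit changes by a bounded factor. Koebe's theorem then gives $|\Phi_t'|\asymp1/D$ on $\{|u|<3/4\}$. By the Cauchy estimates there is a real constant $D_*$ with $|D_*|\asymp D$ such that
$$
\Phi_t'(q(t)+x)=\frac{1+O(\sqrt\e)}{D_*},\qquad |\Phi_t(q(t)+x)-u_0|\le\frac1{\e D}+C|t-t_0|=o(w)
$$
for $t\in\Omega$ and $|x|<4\e$. Shortening the first part by a bounded amount, we may assume that $|D_*|\le D$.

Let $\Theta_t$ be the inverse of $x\mapsto\Phi_t(q(t)+x)$, $|x|<4\e$. Take $u$ in its domain and $|v|\le\rho_k^{10}$. By bounded distortion the orbits of $(u,v)$ and $(u,0)$ stay within distance $O(D|v|)=O(\rho_k^9)$ up to time $n$. In particular the orbit of $(u,v)$ follows that of $F^{-m}\omega$ during the last $m$ steps. The stable contraction along this piece is $O(|\Jac F|^m)$, so the orbit ends within $O(|\Jac F|^{m/2})$ of the leaf. Thus in the gate $\g$ the point $F^n(u,v)$ has coordinates
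\begin{equation}\label{eq:trans}
x'=\Theta_t(u)+O(\rho_k^9),\qquad|y'|\le\rho_k^{20},\qquad\text{where }\Theta_t'=D_*(1+O(\sqrt\e)).
\end{equation}

For $|x|<\e$ and a fixed value of $\tilde\mu$, the equation $\mu=\Phi_t(q(t)+x)$ has exactly one solution $\mu\in D(u_0,w)$, by Rouch\'e's theorem. Hence $\mu'=\Theta_t(\mu)$ and $\tilde\mu$ map a patch $\Omega'$ biholomorphically onto $D(0,\e)\times\Delta$, and \eqref{eq:move} holds there.

Put $H'=F^n\circ H$ and $A'=AD_*$. A point with $|A'|(|x|^2+|y|)<\e$ is in the range of $H$. By \eqref{eq:fold} and (iv), the first coordinate of its image is within $2\e/|D_*|$ of $\mu$, so it lies in the domain of $\Theta_t$. Now \eqref{eq:fold} and \eqref{eq:trans} show that $H'$ is a fold with error $e+O(\sqrt\e)$.
\end{proof}

\subsection{Two lemmas on thick Cantor sets}

\begin{lemma}\label{lem:good}
Let $K\subset\R$ be a Cantor set of thickness at least $\tau\ge75$. There is $\zeta\in K$ such that, for $0<d\le\frac13\diam K$, every gap that meets $(\zeta-d,\zeta+d)$ has length at most $75d/\tau$.
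\end{lemma}

\begin{proof}
Let $l_n=5^{-n}\diam K/3$. We construct nested closed intervals $I_n$ of length $l_n$ such that every gap meeting the open $l_n$-neighborhood of $I_n$ has length at most $15l_n/\tau$. For $I_0$ take the middle third of the convex hull of $K$. Given $I_n$, at most one gap of length larger than $3l_n/\tau$ meets its $l_n$-neighborhood, by the definition of thickness. This gap has length at most $l_n/5$. So one of the two outer fifths of $I_n$ is at distance at least $l_n/5$ from it, and we take that fifth as $I_{n+1}$. The common point $\zeta$ of the $I_n$ has the required property.
\end{proof}

The following is a variant of Newhouse's gap lemma \cite{Ne}.

\begin{lemma}\label{lem:gap}
Let $K$ have thickness at least $2L$, where $L\geq1$. Let $\mathcal X\subset\R$ be compact, and let $x_0\in\mathcal X$ lie in $K$ or in a gap of length at most $d$. Suppose that for every $x\in\mathcal X$ with $|x-x_0|\le2Ld$ and every $0<s\le d$ there is $x'\in\mathcal X$ with $s\le|x-x'|\le Ls$. Then $\mathcal X\cap K\ne\emptyset$.
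\end{lemma}

\begin{proof}
Suppose that $x_n$ lies in a gap $J_n$ with $|J_n|\le2^{-n}d$. Choose $x_{n+1}\in\mathcal X$ with $|J_n|\le|x_{n+1}-x_n|\le L|J_n|$. If $x_{n+1}\notin K$, it lies in a different gap $J_{n+1}$, and thickness gives $|J_{n+1}|\le|J_n|/2$. All these points stay within $2Ld$ of $x_0$. If the process does not stop, they converge to a point of $\mathcal X\cap K$.
\end{proof}

\section{Chains of folds and proof of Proposition A}\label{sec:A}

\subsection{Notation}

After iterating backwards, we may assume that the two tangency points of (H2) are $(\hat q_0,0)$ and $(\hat q_1,0)$, with $|\hat q_m|<1/4$.

\begin{definition}
Let $k\ge2$ and $\e=\e_k$. A \emph{chain of length $k$} consists of a patch $\Omega_k$, gates $\g_0,\dots,\g_{k-1}$ over it, and iterates $T_1,\dots,T_{k-1},E$ of $F$, with the following properties.
\begin{enumerate}[(C1)]
\item $T_i$ is a fold from $\g_{i-1}$ to $\g_i$ with range $\e$, height $\rho_i^{10}$ and coefficient $A_i$, where
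$$
1/C\le10\,|A_i|\,\rho_{i-1}^2/\rho_i\le1
$$
and $C$ is the constant of Lemma \ref{lem:steer}. For $i\le k-2$ it has offset $0$ and error $3\eta$. The fold $T_{k-1}$ has offset $\mu$ and error $2\eta$.
\item $E$ is a fold from $\g_{k-1}$ to the saddle gate with range $\e$, height $\rho_k^{10}$, error $\eta$, offset $\xi$ and coefficient $B$, where $\e^{-1}\le|B|\le\e^{1000}\rho^{h_k-\ell_k}$.
\item $(\mu,\xi)$ maps $\Omega_k$ biholomorphically onto $D(0,\e)^2$. The functions $t$ and $q_i$ oscillate by at most $\e^{1000}$ on $\Omega_k$.
\item For $m=0,1$, the center of $\g_m$ is within $o(1)$ of $(\hat q_m,0)$, and $|\nu_m|\asymp1$. For $i\ge2$, the center of $\g_i$ is within $\e_i$ of the center of $\g_{j(i)}$, and $1/2\le\nu_i/\nu_{j(i)}\le2$.
\end{enumerate}
\end{definition}

Note that (C4) implies $|\nu_i|^{\pm1}\le C2^k\le1/\e$.

\subsection{Proof of Proposition A}

We first prove Proposition A assuming the following two statements, in which $\rho$ is small enough, independently of $k$.

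\begin{prop}\label{prop:start}
There is a chain of length $2$ with $|t-t_*|=o(1)$ on $\Omega_2$.
\end{prop}

\begin{prop}\label{prop:step}
Every chain of length $k$ extends to a chain of length $k+1$ with the same $\g_0,\dots,\g_{k-1}$ and $T_1,\dots,T_{k-1}$, and with $\Omega_{k+1}\Subset\Omega_k$.
\end{prop}

Every patch contains real points, so there is a real parameter $t\in\bigcap\Omega_k$, as close to $t_*$ as we wish. Fix it, and let $\mathcal D_i=\{|x|<\rho_i,\ |y|<\rho_i^2\}$ in the gate $\g_i$. By (C1) for the chain of length $i+2$, the map $T_i$ satisfies on $\mathcal D_{i-1}$
$$
|x'|\le(2+9\eta)|A_i|\rho_{i-1}^2\le\rho_i/2,\qquad|y'|\le\rho_i^{10}\le\rho_i^2/2 .
$$
Thus $T_i(\mathcal D_{i-1})\subset\frac12\mathcal D_i$, and all points of all $\mathcal D_i$ return to the chart infinitely often. By the standard filtration for H\'enon maps \cite{BS}, their forward orbits stay in one bounded set. In particular $\mathcal D_0$ lies in a Fatou component $\mathcal U$ with bounded orbits, and $\mathcal U$ meets $\R^2$.

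Each $T_i:\mathcal D_{i-1}\to\mathcal D_i$ contracts the Kobayashi metric by a fixed factor. Hence the Kobayashi diameter of $T_i\circ\dots\circ T_1(\mathcal D_0)$ in $\mathcal D_i$ tends to $0$. The iterates of $F$ are uniformly bounded on the $\mathcal D_i$, so $\diam F^n(\mathcal D_0)\to0$ by the Schwarz lemma. All limit maps on $\mathcal U$ are therefore constant, and $\mathcal U$ is contracting.

The orbit of a point $z\in\mathcal D_0$ accumulates on a limit $z_\infty$ of centers of gates. The point $z_\infty$ lies on a leaf, so it would belong to $\Lambda_0$ if it were periodic. By (C4) it is within $o(1)$ of one of the two tangency points, and these lie outside the hyperbolic set $\Lambda_0$. So $z_\infty$ is not periodic. If $F^m(\mathcal U)=\mathcal U$ for some $m\geq1$, then $|F^{n+m}(z)-F^n(z)|\to0$ and hence $F^m(z_\infty)=z_\infty$, a contradiction. Since $F$ is invertible, $\mathcal U$ is wandering. \hfill$\square$

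\subsection{Proof of Proposition \ref{prop:start}}

Let $\e=\e_2$ and $m\in\{0,1\}$. At $t_*$, an iterate $F^{n_m}$ sends $(\hat q_m,0)$ to a point $(0,v_m)$ with $|v_m|<1/4$. Its first coordinate is
$$
\Delta_m(t)+a_m(u-\hat q_m(t))^2+b_mv+\text{higher order terms},
$$
where $\hat q_m(t)$ is the critical point on $\{v=0\}$ and $a_m,b_m\neq0$. By (H2) the splitting functions $(\Delta_0,\Delta_1)$ are coordinates near $t_*$.

Let $n$ be minimal with $|\Jac F|^{n/2}\le\rho_2^{11}$, and put $s=|\lambda(t_*)|^{-n}$. Then $\e\le s=o(1)$ by \eqref{eq:diss}. Suppose that $|u|<s/C$, $|v|<1/2$ and $|t-t_*|\le1/n$. By bounded distortion, the second coordinate of $F^n(u,v)$ is at most $\rho_2^{10}$ in modulus, and the first is $u\,\chi(u,v,t)/s$ with $\chi$ holomorphic and $|\chi|\asymp1$. Rescale by
$$
u=\hat q_m(t)+\sqrt s\,X,\qquad v=s\,(a_m/b_m)\,Y,\qquad\Delta_m=s\,\sigma_m .
$$
The first coordinate of $H_m=F^{n+n_m}$ becomes $\varphi_m(\sigma_m+a_m(X^2+Y))+o(1)$, where $\varphi_m(Z)=Z\chi(sZ,v_m,t_*)$.

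Lemma \ref{lem:taylor} gives a gate $\g_m$ on the leaf $\{v=0\}$ that satisfies (C4). For $|\sigma|\le\e$, the map $H_m$ is a fold from $\g_m$ to the saddle gate, with coefficient $\asymp1/s$, range $\e^2$, error $o(\eta)$ and height $\rho_2^{10}$. Its offset is the critical value $\mu_m=\varphi_m(\sigma_m)+o(1)$, which vanishes at $t_*$. Hence $(\mu_0,\mu_1)$ maps a patch biholomorphically onto $D(0,\e^2)^2$. On this patch $|\sigma|\le C\max|\mu_m|$ and $|t-t_*|\le Cs\max|\mu_m|$.

Apply Lemma \ref{lem:steer} twice, with $u_0=0$, $t_0=t_*$ and $w=\e^2$. First steer $H_0$ into $\g_1$, with $D\asymp s/\rho$ chosen so that $|A|D=\rho_1/(10\rho_0^2)$. This gives $T_1$. Then steer $H_1$ into the saddle gate with $D=\rho^{-1/2}$. This gives $E$.

Since $\e^{1000}=\rho^{0.396}$ and $h_2-\ell_2=-1$, the coefficient $|B|\asymp\rho^{-1/2}/s$ satisfies (C2). By \eqref{eq:move} we have $\sigma=O(\rho^{1/2}/\e)$ on the final patch. So $t,q_0,q_1$ oscillate by at most $\e^{1000}$. \hfill$\square$

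\subsection{Proof of Proposition \ref{prop:step}}

Write $\e=\e_k$, $j=j(k)$ and $M=2^{k-j}$, so that $4\le M\le2^{20}$. Lemma \ref{lem:num} gives $\rho^{h_k}\le\e^{25}$, and $\rho^{\ell_i}\le\e^{50}$ for $j<i\le k$.

\subsubsection*{Step 1: Closing the last folds into a cycle}

Let $t_1\in\Omega_k$ be the parameter with $\mu=\xi=0$. Let $K_t=\lambda^{-n}\mathcal K_t$, with $n$ chosen so that $K_{t_1}\subset(-\e/2,\e/2)$ and $\diam K_{t_1}\asymp\e$. This is again a subset of $\Lambda$ of thickness at least $\tau$. Let $\zeta\in K_{t_1}$ be given by Lemma \ref{lem:good}. The points of $\Lambda$ move by $O(\e^{1000})$ over $\Omega_k$. Hence for all real $t\in\Omega_k$ and $\e^4\le d\le10\e^2$,
\begin{equation}\label{eq:gaps}
\text{every gap of $K_t$ that meets $(\zeta-d,\zeta+d)$ has length at most $200d/\tau$.}
\end{equation}

Apply Lemma \ref{lem:steer} to $E$, with base parameter $t_1$, $u_0=\zeta$, $w=\e/2$, target $\g_j$, and
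$$
D=\rho^{h_k-\ell_k}\e^{10-10/M}/|B| .
$$
By (C2) we have $\e^{-990}\le D\le1/\rho_k$. We obtain a fold $E'$ from $\g_{k-1}$ to $\g_j$ with coefficient $B'$, offset $\xi'$, error $\eta+o(\eta)$ and height $\rho_k^{20}$. On its patch
\begin{equation}\label{eq:xi}
|\xi-\zeta|\le\e^{900}.
\end{equation}

We rescale the cycle $T_{j+1},\dots,T_{k-1},E'$ as in \cite{B18}. Since $M-1$ is odd, there are unique non-zero real numbers $s_j,\dots,s_{k-1}$ with $s_i=A_is_{i-1}^2$ for $i>j$ and $s_j=B's_{k-1}^2$. Substitution shows that $|s_i|\asymp\rho_i(\rho_k\e^{10})^{-2^{i-k}}$. In particular $\rho_i=o(s_i)$, and
\begin{equation}\label{eq:s}
|s_j|\asymp\rho^{h_k}\e^{-10/M},\qquad|s_{k-1}|\asymp\rho_{k-1}\rho_k^{-1/2}\e^{-5}.
\end{equation}
Both are $O(\e^{20})$. In the gate $\g_i$ we use $X=x/s_i$ and $Y=y/s_i^2$. We use the parameters
$$
c_1=\mu/s_{k-1},\qquad c_2=\xi'/s_j,
$$
and restrict to the patch $\Omega=\{|c_1|,|c_2|<2\}$.

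Let $\|X,Y\|=\max(1,|X|,|Y|^{1/2})$. Each fold of the cycle now has the form
$$
X'=X^2+Y+\text{offset}+o(\|X,Y\|^2),\qquad Y'=o(1).
$$
Define the return map $R$ to $\g_j$, and the exit map $Q$ from $\g_j$ to the saddle gate, by
$$
R=E'\circ T_{k-1}\circ\dots\circ T_{j+1},\qquad Q=E\circ T_{k-1}\circ\dots\circ T_{j+1}.
$$
Put $\beta=Bs_{k-1}^2$, so that $\rho_k^2\le|\beta|\le\e^{900}$, and put $W=(\e^2/|\beta|)^{1/M}$. The components of $R$ and $Q$ satisfy
\begin{align}
R_1&=\bigl((X^2+Y)^{M/4}+c_1\bigr)^2+c_2+o(\|X,Y\|^M),&|R_2|&\le\rho_k^{18},\label{eq:R}\\
Q_1&=\xi+\beta\Bigl[\bigl((X^2+Y)^{M/4}+c_1\bigr)^2+o(\|X,Y\|^M)\Bigr],&|Q_2|&\le\rho_k^{10},\label{eq:Q}
\end{align}
for $\|X,Y\|\le W^{1/M}$ and $\|X,Y\|\le W$ respectively.

We must check that these points stay within the ranges of the folds. The numbers $m_i=|s_i|W^{2^{i-j}}$ satisfy $m_i=|A_i|m_{i-1}^2$ and $|B|m_{k-1}^2=\e^2$. Since $|B|\ge\e^{-1}$ and $|A_i|\ge\e^{-2}$, all $m_i$ are at most $\e^{3/2}$. For $\|X,Y\|\le W$, the quantity $|A|(|x|^2+|y|)$ is $O(m_i)$ at $T_i$ and $O(\e^2)$ at $E$. For $\|X,Y\|\le W^{1/M}$, it is $O(m_j)$ at $E'$. All of these are smaller than $\e$.

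\subsubsection*{Step 2: Leaving the cycle}

Let $\Gamma_0$ be a large constant, depending only on $C_0$. Choose the integer $l$ with
$$
\Gamma:=M^{-l}\log W\in[\Gamma_0,M\Gamma_0),
$$
and put $n_*=M^{l+1}$. Then $n_*\asymp\log(1/\e)$ and $|\beta|e^{n_*\Gamma}=\e^2$. Let
$$
\mathcal S=\{X:\ \Gamma-\kappa\Gamma_0/4<\log|X|<\Gamma-1,\ |\arg X|<1\},
$$
and let $I_*$ be the middle third of $\mathcal S\cap\R$ on the logarithmic scale.

For $(X,Y)\in\mathcal S\times\D$ put $(X_i,Y_i)=R^i(X,Y)$. By \eqref{eq:R},
$$
X_{i+1}=X_i^M(1+e_i),\qquad e_i=O(|X_i|^{-2})+o(1).
$$
Inductively $|X|\le|X_i|\le\exp(M^i\Gamma)$. Hence \eqref{eq:R} applies for $i<l$, and \eqref{eq:Q} applies for $i=l$ and gives $Q_1=\xi+\beta X_l^M(1+e_l)$. The first coordinate of $Q\circ R^l$ is therefore
\begin{equation}\label{eq:G}
\xi+\beta\,e^{n_*G(X,Y,t)},\qquad G=\log X+\sum_{i=0}^l\frac{\log(1+e_i)}{M^{i+1}}=\log X+O(|X|^{-2})+o(1).
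\end{equation}
The function $G$ is real holomorphic on $\mathcal S\times\D\times\Omega$, and the constant in $O(|X|^{-2})$ is absolute. Since $(1-\kappa/3)\Gamma\le\operatorname{Re}G\le\Gamma$ and $e^{n_*\Gamma}\le\rho_k^{-2}$, we have
\begin{equation}\label{eq:dist}
\e^3\le|\beta e^{n_*G}|\le\e^2 .
\end{equation}

For real $t\in\Omega$, the function $X\mapsto\xi+\beta e^{n_*G(X,0,t)}$ is monotone on $I_*$. By \eqref{eq:xi} and \eqref{eq:G}, its image contains an interval that is independent of $t$ and consists of the points on one side of $\zeta$ at distance between $d$ and $3d$, for some $d\in[\e^3,\e^2]$. By \eqref{eq:gaps} there is a point $u_1(t)\in K_t$, moving by continuation, that stays in this interval. Define the continuous function $X_*(t)\in I_*$ by
\begin{equation}\label{eq:Xstar}
\xi+\beta e^{n_*G(X_*(t),0,t)}=u_1(t).
\end{equation}

\subsubsection*{Step 3: Passing through the eggbeater}

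This step is a quantitative form of parabolic implosion \cite{La,BSU}. We only need to perturb one real orbit, so we can do without Fatou coordinates.

Let $g_t(X)=R_1(X,0)$. On $\{|X|<3e^\Gamma\}$ it equals $(X^{M/2}+c_1)^2+c_2+o(1)$. The polynomial $X^M+\hat c$ has a double fixed point $\hat X$ for suitable $0<\hat c<\hat X<1$. Take $c_1=0$, and $c_2$ real and near $\hat c$. On $[\hat c/2,2e^\Gamma]$ we have $g_t'\asymp1$ and $g_t''\asymp1$, both positive. The function $V(X)=g_t(X)-X$ attains its minimum $\vartheta=c_2-\hat c+o(1)$ on this interval at a point $X_{\min}$ near $\hat X$. For small $\vartheta>0$,
$$
V(X)\asymp\vartheta+(X-X_{\min})^2 .
$$

Let $x_i=g_t^i(c_2)$ and $V_i=V(x_i)$, and let $N$ be the first index with $x_N\ge X_*(t)$. Comparison with $\int dX/V$ and $\int dX/V^2$ gives
$$
N\asymp\vartheta^{-1/2},\qquad\sum_{i<N}1/V_i\asymp\vartheta^{-3/2}.
$$
As a function of $c_2$, the integer $N$ is locally constant unless $x_N=X_*(t)$. It cannot be constant when $\vartheta$ varies by a large bounded factor. So we can choose $c_2=c$ such that
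\begin{equation}\label{eq:S}
x_N=X_*(t),\qquad S:=\sum_{i=0}^N\frac1{V_i}\asymp\rho_k^{-1/2}\e^{-5}.
\end{equation}
Let $t_0$ be the parameter $(c_1,c_2)=(0,c)$, and write $g=g_{t_0}$ and $u_1=u_1(t_0)$. From now on $x_i,V_i,N,S$ refer to $t_0$.

We have $V_{i+1}=g(x_{i+1})-g(x_i)=g'(x_i)V_ie^{O(V_i)}$ and $\sum V_i=O(1)$. Hence
\begin{equation}\label{eq:der}
(g^{N-i})'(x_i)\asymp1/V_i .
\end{equation}
Consider a complex sequence with $x'_{i+1}=g(x_i')+e_i$, and put $\psi_i=(x_i'-x_i)/V_i$. As long as $\psi_i$ is small, $\psi_{i+1}=(1+O(V_i))\psi_i+e_i/V_{i+1}$. Therefore
\begin{equation}\label{eq:gron}
\max_{i\le N}|\psi_i|\le C\bigl(|x_0'-x_0|+S\max|e_i|\bigr),
\end{equation}
provided that the right side is below a small constant. The same argument bounds the difference of two such sequences in terms of the differences of their data.

Introduce the parameters $\sigma=(\sigma_1,\sigma_2)$ by
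$$
c_1=\sigma_1/S,\qquad c_2=c+\sigma_2/S .
$$
By \eqref{eq:gron}, the function $\Pi(X,\sigma)=g_t^N(X)$ is holomorphic, with values in $\mathcal S$, on a polydisk of fixed size around $(c,0)$. Since $R_1(X,Y)=g_t(X)+O(Y)$, $|R_2|\le\rho_k^{18}$ and $S\le1/\rho_k$, we also have there
\begin{equation}\label{eq:RN}
R^N(X,Y)=(\Pi(X,\sigma),0)+O(\rho_k^{17})\qquad\text{for }|Y|\le\rho_k^{18}.
\end{equation}
By \eqref{eq:der}, $\partial_X\Pi(c,0)\asymp1$. The derivative of $\sigma\mapsto\Pi(c_2,\sigma)$ with respect to $\sigma_m$ at $0$ is
$$
\pi_m=\sum_{i=0}^{N-1}\frac{(g^{N-i-1})'(x_{i+1})}{S}\,\partial_{c_m}g_t(x_i)+O(1/S).
$$
The weights in this sum are positive. By \eqref{eq:der} their total is comparable to $1$, and those with $x_i>1$ contribute $O(1/S)$. Since $\partial_{c_2}g_t=1+o(1)$ and $\partial_{c_1}g_t=2X^{M/2}+o(1)$ at $t_0$, we obtain
\begin{equation}\label{eq:form1}
\pi_2\asymp1,\qquad|\pi_1|\le3\pi_2 .
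\end{equation}

\subsubsection*{Step 4: The new gate}

We look for a leaf that passes through $\g_j$ at a large but bounded height $Y$, so that it escapes from the cycle. Its critical value should land exactly on $K_{t_0}$.

In the coordinates $(X,Y)$ of $\g_j$, write the leaf of $\omega\in\Sigma$ as $Y=\delta_\omega(X,t)$, where
$$
\delta_\omega(X,t)=\nu_j\,s_j^{-2}\,(\gamma_\omega-\gamma_{\omega_j})(q_j(t)+s_jX,t).
$$
If $\Gamma_0$ is large in terms of $C_0$, then (L1) and (L2) give $\omega^0\in\Sigma$ such that $\delta:=\delta_{\omega^0}(0,t_0)$ satisfies $\delta^{M/2}\in I_*$. Let
$$
\Sigma'=\{\omega\in\Sigma:\ |\delta_\omega(0,t_0)-\delta|\le1/n_*\}.
$$
For $\omega\in\Sigma'$, the function $\gamma_\omega-\gamma_{\omega_j}$ has no zeros and is bounded by $1$ on a domain of fixed size in $(u,t)$. Its modulus at $(q_j(t_0),t_0)$ is at least $\rho_k^3$. By Harnack's inequality, its logarithm has derivative $O(\log1/\e)$ near that point. With (C3) this gives
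$$
\delta_\omega(X,t)=\delta+o(1)\qquad\text{for }|X|<1,\ t\in\Omega .
$$

By \eqref{eq:R}, the map $R$ sends $\{|X|<1,\ |Y-\delta|<1\}$ into $\mathcal S\times\D$. Put
$$
\Psi_\omega(X,\tilde Y,t)=G\bigl(R(X,\delta_\omega(X,t)+\tilde Y),t\bigr).
$$
Then $\Psi_\omega=\varphi(X^2+\tilde Y,t)+o(1)$, where
$$
\varphi(Z,t)=G\Bigl(\bigl((Z+\delta)^{M/4}+c_1\bigr)^2+c_2,\,0,\,t\Bigr).
$$
By \eqref{eq:G}, $\varphi$ differs from the logarithm of the first argument by $O(|\delta|^{-M})+o(1)$. Since $|\delta|$ is large, at $(0,t_0)$ we have, each up to a factor between $1/2$ and $2$,
\begin{equation}\label{eq:form2}
|\partial_Z\varphi|\approx\frac M{2|\delta|},\qquad|\partial_{c_1}\varphi|\approx2|\delta|^{-M/4},\qquad|\partial_{c_2}\varphi|\approx|\delta|^{-M/2}.
\end{equation}
So Lemma \ref{lem:taylor} applies to $\Psi_\omega$, with parameters $(c_1,c_2-c)$. Let $X_\omega(t)$ be the critical point and $G_\omega(t)=\varphi(0,t)+o(1)$ the critical value. The corresponding critical value of the first coordinate of $Q\circ R^{l+1}$ on the leaf is
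$$
U_\omega(t)=\xi+\beta e^{n_*G_\omega(t)} .
$$

Fix $t=t_0$. Then $G_\omega$ is the extremum of $G\circ R$ on the real arc of the leaf over a small fixed interval around $X=0$. It is a minimum for all $\omega\in\Sigma'$, or a maximum for all. So $G_\omega-G_{\omega'}$ lies between the values of $\Psi_\omega(X,0)-\Psi_{\omega'}(X,0)$ at $X=X_\omega$ and at $X=X_{\omega'}$. These two values have the same sign. By \eqref{eq:form2} and (L1), their moduli are comparable to $|\delta_\omega(0)-\delta_{\omega'}(0)|$. With $d=|U_{\omega^0}-\xi|\in[\e^3,\e^2]$ we get
$$
|U_\omega-U_{\omega'}|\asymp d\,n_*\,|\delta_\omega(0)-\delta_{\omega'}(0)|\qquad(\omega,\omega'\in\Sigma').
$$
The constants here depend only on $C_0$, because $M\le2^{20}$ and $|\delta|\le e^{M\Gamma_0}$.

By \eqref{eq:gaps} and \eqref{eq:xi}, the point $U_{\omega^0}$ lies in $K_{t_0}$ or in a gap of length at most $400d/\tau$. By (L1) and (L2), the compact set $\mathcal X=\{U_\omega:\omega\in\Sigma'\}$ satisfies the hypothesis of Lemma \ref{lem:gap} at the scale $400d/\tau$, with $L$ depending only on $C_0$, provided that $\tau$ is large in terms of $C_0$. Hence there is $\omega\in\Sigma'$ with
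$$
u_2:=U_\omega(t_0)\in K_{t_0}.
$$
Define the gate $\g_k$ by $\omega_k=\omega$, $q_k=q_j+s_jX_\omega$ and $\nu_k=\nu\nu_j$, with $\nu$ from Lemma \ref{lem:taylor}. Its coordinates are $x=s_j(X-X_\omega)$ and $y=s_j^2\nu\tilde Y$, and it satisfies (C4).

\subsubsection*{Step 5: Two independent folds}

Restrict to $|\sigma_1|,|\sigma_2|<\e$, and define
\begin{align*}
H_1&=Q\circ R^{l+N}\circ E',&\mu_1&=\xi+\beta e^{n_*G(\Pi(c_2,\sigma),0,t)},\\
H_2&=Q\circ R^{l+1},&\mu_2&=U_\omega(t).
\end{align*}
By \eqref{eq:Xstar}, \eqref{eq:S} and Step 4, we have $\mu_m(t_0)=u_m\in K_{t_0}$. Put $d_m=u_m-\xi(t_0)$, so that $\e^3\le|d_m|\le\e^2$ by \eqref{eq:dist}.

We claim that $H_1$ and $H_2$ are folds to the saddle gate, from $\g_{k-1}$ and $\g_k$ respectively. They have offsets $\mu_1$ and $\mu_2$, range $\e^5$, height $\rho_k^{10}$, errors $\eta+o(\eta)$ and $o(\eta)$, and coefficients
\begin{equation}\label{eq:coef}
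|\tilde A_1|\asymp|d_1|\,n_*/s_{k-1}^2,\qquad|\tilde A_2|\asymp|d_2|\,n_*/s_j^2 .
\end{equation}
For $H_1$, a point in this range is sent by $E'$ to a point with $X-c_2=O(\e^2)$ and $|Y|\le\rho_k^{18}$. By \eqref{eq:RN} and \eqref{eq:G}, its final first coordinate is
$$
\mu_1+d_1n_*\,\partial_XG(X_*,0,t_0)\,\partial_X\Pi(c,0)\,(X-c_2)\bigl(1+O(n_*\e)\bigr)+O(\rho_k^{16}).
$$
Since $n_*\e=o(\eta)$, the claim follows from \eqref{eq:fold} for $E'$. For $H_2$, the range corresponds to $|X-X_\omega|^2+|\tilde Y|=O(\e^2)$. The final first coordinate is
$$
\mu_2+d_2n_*(\Psi_\omega-G_\omega)\bigl(1+O(n_*\e)\bigr),
$$
and the claim follows from Lemma \ref{lem:taylor}.

Next we show that the offsets are independent. By \eqref{eq:xi} and the Cauchy estimates on $\Omega$, we have $\xi-\xi(t_0)=O(\e^{900}/S)$. Therefore
$$
\mu_1-u_1=d_1n_*\bigl(L_1(\sigma)+o(\e)\bigr),\qquad\mu_2-u_2=\frac{d_2n_*}S\bigl(L_2(\sigma)+o(\e)\bigr),
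$$
where
$$
L_1(\sigma)=\partial_XG(X_*,0,t_0)\,(\pi_1\sigma_1+\pi_2\sigma_2),\qquad L_2(\sigma)=\partial_{c_1}\varphi(0,t_0)\,\sigma_1+\partial_{c_2}\varphi(0,t_0)\,\sigma_2 .
$$
By \eqref{eq:form1}, the second coefficient of $L_1$ is comparable to $1$, and the first is at most three times as large in modulus. By \eqref{eq:form2}, the first coefficient of $L_2$ is comparable to $1$ in modulus, and the second is at most a tenth of it. So the linear map $(L_1,L_2)$ and its inverse are bounded. It follows that $(\mu_1,\mu_2)$ maps a patch $\Omega'\ni t_0$, contained in $\{|\sigma_1|,|\sigma_2|<\e\}$, biholomorphically onto
$$
D(u_1,\e^5)\times D(u_2,\e^5/S).
$$

By (C3) and the Cauchy estimates in $(c_1,c_2)$, on $\Omega'$ we have
\begin{equation}\label{eq:osc}
|t-t_0|=O(\e^{1000}/S),\qquad q_i(t)-q_i(t_0)=O(1/S)\quad(0\le i\le k).
\end{equation}
By \eqref{eq:s} and \eqref{eq:S}, the offset of $T_{k-1}$ satisfies
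$$
|\mu|=|s_{k-1}\sigma_1|/S=O(\e\rho_{k-1})=o(\eta)\,|A_{k-1}|\,\rho_{k-2}^2 .
$$
So over $\Omega'$ the map $T_{k-1}$ is a fold with offset $0$ and error $3\eta$.

\subsubsection*{Step 6: The new chain}

We apply Lemma \ref{lem:steer} twice, with base parameter $t_0$. Its hypotheses (ii) and (iii) follow from $u_1,u_2\in K_{t_0}$, \eqref{eq:osc} and (C4).

First steer $H_1$ into $\g_k$, with $w=\e^5$ and $D=\rho_k/(10\rho_{k-1}^2|\tilde A_1|)$. By \eqref{eq:s} and \eqref{eq:coef}, $D\asymp\e^{-10}/(|d_1|n_*)$. This lies between $\e^{-11}$ and $\e^{-13}$, so (iv) holds. The resulting fold $T_k$ has error at most $2\eta$, and its coefficient satisfies (C1).

Then steer $H_2$ into the saddle gate, with $w=\e^5/S$ and $D=S\e^{-7}\le1/\rho_k$. By \eqref{eq:s}, \eqref{eq:S} and \eqref{eq:coef}, and then by \eqref{eq:budget},
$$
S\le|\tilde A_2|D\le\rho^{-2h_k-r_k/2}\e^{-12}\le\rho^{h_{k+1}-\ell_{k+1}}\e^{4988}\le\rho^{h_{k+1}-\ell_{k+1}}\e_{k+1}^{1000}.
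$$
In particular $|\tilde A_2|D\rho_k^2\le\rho_{k+1}$, so (iv) holds. The resulting fold is the new $E$. It has error $o(\eta)\le\eta$ and height $\rho_k^{20}\le\rho_{k+1}^{10}$, and its coefficient satisfies (C2) for $k+1$.

The offsets of $T_k$ and of the new $E$ map a patch in $\Omega'$ biholomorphically onto $D(0,\e)^2$. Let $\Omega_{k+1}$ be the preimage of $D(0,\e_{k+1})^2$. Then $\Omega_{k+1}\Subset\Omega_k$, and the bounds on the oscillation in (C3) follow from \eqref{eq:osc}. All ranges are at least $\e_k\geq\e_{k+1}$, so we have a chain of length $k+1$.

The constants in (C1)--(C4) have not changed, and all estimates above depend only on these constants and on the data fixed in Section \ref{sec:prelim}. So one choice of $\rho$ works for all $k$. \hfill$\square$

\end{document}
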